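\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\alg}{\mathrm{alg}}

\title[Canonical metrics in transcendental classes]
{Canonical metrics that exist only in transcendental K\"ahler classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a projective threefold that has K\"ahler metrics of constant scalar
curvature but no K-semistable polarisation. Thus a projective manifold with an extremal
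metric need not have an extremal Hodge metric, and three is the smallest dimension where
this happens. The same threefold carries a vector bundle that is stable for a K\"ahler
class and unstable for every ample class.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective manifold that carries an extremal K\"ahler metric, for instance
one of constant scalar curvature (cscK). Can we always find an extremal metric on $X$
that is a Hodge metric, i.e.\ whose class is rational? The answer is known to be positive
in the following situations:

\begin{itemize}
\item If $H^0(X,\Omega^2_X)=0$, the rational classes are dense in the K\"ahler cone, and
the extremal classes form an open set by a theorem of LeBrun and Simanca \cite{LS93}.
\item If $K_X$ is semiample and $A$ is ample, then $K_X+\epsilon A$ contains a cscK metric
for small $\epsilon>0$, by a theorem of Jian, Shi and Song \cite{JSS19}.
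\end{itemize}

K-stability has been extended from polarisations to arbitrary K\"ahler classes
\cite{DR17, SD18}, and there has been much progress on the Yau--Tian--Donaldson
correspondence in both settings, see \cite{Tru26a, Tru26b} and the references there. A
positive answer to the question would mean that the algebraic theory suffices to decide
whether a projective manifold has a canonical metric at all. We show that it does not. Let
us call a K\"ahler class \emph{ample} if it belongs to the real N\'eron--Severi space
$\NS(X)_\R$, and \emph{transcendental} otherwise.

\begin{theorem}\label{thm-main}
For every $n\geq 3$ there exists a projective manifold $X$ of dimension $n$, without
nonzero holomorphic vector fields, such that:
\begin{itemize}
\item $X$ carries a cscK metric.
\item No polarisation of $X$ is K-semistable, and no ample class contains an extremal
metric.
\end{itemize}
If $n\neq 4$ we can choose $X$ to be simply connected.
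\end{theorem}

The bound on the dimension is optimal, cf.\ Proposition~\ref{prop-surfaces}. To our
knowledge the question was open in every dimension $n\geq3$. The closest earlier results
are those of Ross \cite{Ros06} and Panov--Ross \cite{PR09}, who showed that a surface with
ample canonical bundle can have \emph{some} unstable polarisations; of course its canonical
polarisation is stable. Irrational numbers also appear in the study of ruled manifolds in
\cite{ACGT08}, as parameters of destabilising degenerations. Theorem~\ref{thm-main} is not
a matter of irrational coefficients: the cscK classes form a nonempty open subset of
$H^{1,1}(X,\R)$ that misses the whole vector space $\NS(X)_\R$. Note also that the
phenomenon is not birational, since every projective variety has a model with a cscK Hodge
metric \cite{SD26}.

The threefold is an explicit $\PP^1$-bundle $\PP(E)$ over a surface $S$ of general type.
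If we add to an ample class on $S$ a class orthogonal to $\NS(S)$, the volume decreases,
but the degrees of the curves and the slopes of the sheaves do not change. Once the volume
is small, the criterion of Chen and Song--Weinkove \cite{Che00, SW08} yields a cscK metric,
however unstable the ample class was. We choose $E$ so that it is stable only for very
unstable polarisations of $S$. Then Hong's theorem \cite{Hon99} gives a cscK metric in a
transcendental class on $\PP(E)$. On the other hand we check, on the whole ample cone of
$\PP(E)$, that one of two fixed divisors violates the slope inequality of Ross and Thomas
\cite{RT06}.

Under a small deformation of $S$ the transcendental class can become rational. Hence the
existence of a K-semistable polarisation behaves badly in families:

\begin{theorem}\label{thm-family}
There exists a smooth projective family of threefolds $(X_t)_{t\in\Delta}$ over a ball
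such that:
\begin{itemize}
\item Every $X_t$ carries a cscK metric.
\item The set of $t$ such that $X_t$ carries a cscK Hodge metric is dense in $\Delta$.
\item For $t$ outside a countable union of proper analytic subsets, $X_t$ has no
K-semistable polarisation.
\end{itemize}
\end{theorem}

We prove this in Section~\ref{section-applications}, where we also settle the analogous
question for Hermite--Einstein metrics on vector bundles (Theorem~\ref{thm-bundle}).

\section{Basic facts and notation}

Manifolds are connected, and we use the same letter for a divisor and for its class. If
$E$ is a vector bundle, $\PP(E)$ is the bundle of lines in $E$. For vector bundles,
stability always means slope stability.

\subsection{K\"ahler classes and stable bundles}

We will use the following form of the theorem of Demailly and P\u aun.

\begin{theorem}\cite{DP04}\label{thm-DP}
A real $(1,1)$-class $\alpha$ on a projective manifold is K\"ahler if and only if
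$\alpha^{\dim W}\cdot W>0$ for every irreducible subvariety $W$ of positive dimension.
\end{theorem}

Let $S$ be a projective surface. By the Hodge index theorem the intersection form is
nondegenerate on $\NS(S)_\R$ and negative definite on its orthogonal complement
$\NS(S)^\perp\subset H^{1,1}(S,\R)$. We denote by $\alpha_\alg$ the orthogonal projection
of $\alpha\in H^{1,1}(S,\R)$ to $\NS(S)_\R$. The classes $\alpha$ and $\alpha_\alg$ have
the same degree on every curve, so Theorem~\ref{thm-DP} gives:

\begin{lemma}\label{lem-kahler}
If $\alpha_\alg$ is ample and $\alpha^2>0$, then $\alpha$ is a K\"ahler class.
\end{lemma}

The stable bundles that we need come from a standard wall-crossing argument.

\begin{lemma}\label{lem-stable}
Let $\kappa$ be a K\"ahler class on a compact manifold $M$ of dimension $n$, let $N$ be a
line bundle, and let
\[
0\longrightarrow N\longrightarrow V\longrightarrow \sO_M\longrightarrow 0
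\]
be a nonsplit extension. Assume that
$0<-N\cdot\kappa^{n-1}<2D\cdot\kappa^{n-1}$
for every nonzero effective divisor $D$. Then $V$ is $\kappa$-stable.
\end{lemma}

\begin{proof}
The slope of $V$ is $\mu=\frac12N\cdot\kappa^{n-1}<0$. A saturated subsheaf $N'\subset V$
of rank one is a line bundle. If it is contained in $N$, its degree is at most
$2\mu<\mu$. Otherwise it maps isomorphically onto $\sO_M(-D)\subset\sO_M$ for an effective
divisor $D$. The extension does not split, so $D\neq0$ and the degree of $N'$ is
$-D\cdot\kappa^{n-1}<\mu$.
\end{proof}

\subsection{Existence of cscK metrics}

All the analysis that enters the proofs of Theorems~\ref{thm-main} and~\ref{thm-family} is
contained in the following known results.

\begin{theorem}\label{thm-known}
Let $M$ be a compact K\"ahler manifold without nonzero holomorphic vector fields, and let
$\kappa$ be a K\"ahler class on $M$.
\begin{enumerate}[label={\rm(\arabic*)}]
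\item\label{item-J} {\rm\cite{SW08, CC21}} If $M$ is a surface, $K_M$ is ample and the class
\[
2\,\frac{K_M\cdot\kappa}{\kappa^2}\,\kappa-K_M
\]
is K\"ahler, then $\kappa$ contains a cscK metric.
\item\label{item-Hong} {\rm\cite{Hon99, UY86}} Assume that $\kappa$ contains a cscK metric.
Let $E$ be a $\kappa$-stable vector bundle and $\pi\colon\PP(E)\to M$ the projection. Then
$c_1(\sO_{\PP(E)}(1))+k\pi^*\kappa$ contains a cscK metric for every sufficiently large
integer $k$.
\item\label{item-open} {\rm\cite{FS90, LS94}} Assume that $\kappa$ contains a cscK metric,
and let $(M_t)$ be a deformation of $M=M_0$ over a ball. Then every class
$\kappa'\in H^{1,1}(M_t,\R)$ with $(t,\kappa')$ close to $(0,\kappa)$ contains a cscK
metric.
\item\label{item-Don} {\rm\cite{Don05}} If $\kappa$ is rational and contains a cscK metric,
then $(M,\kappa)$ is K-semistable.
\end{enumerate}
\end{theorem}

In the first three statements $\kappa$ is not assumed to be rational. The condition in
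\ref{item-J} goes back to \cite{Che00}; it implies the properness of the Mabuchi functional
by \cite{SW08}, hence the existence of the metric by \cite{CC21}. Its behaviour near nef
classes of volume zero was studied in \cite{SD20}. We approach such a class along a
transcendental direction:

\begin{proposition}\label{prop-lift}
Let $S$ be a projective surface such that $K_S$ is ample and $\NS(S)^\perp\neq0$. For every
ample class $A$ there exists a K\"ahler class $\omega$ with $\omega_\alg=A$ that contains a
cscK metric.
\end{proposition}

\begin{proof}
Choose $\tau\in\NS(S)^\perp$ such that $\tau^2=-A^2$. For $0\leq s<1$ the class
$\omega=A+s\tau$ has square $(1-s^2)A^2>0$, so it is K\"ahler by Lemma~\ref{lem-kahler}. Set
\[
\lambda=2\,\frac{K_S\cdot\omega}{\omega^2}=\frac{2K_S\cdot A}{(1-s^2)A^2},
\qquad \theta=\lambda\omega-K_S .
\]
We have $\theta^2=K_S^2>0$. Since $\lambda\to+\infty$ as $s\to1$, the class
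$\theta_\alg=\lambda A-K_S$ is ample for $s$ close to $1$. Then $\theta$ is K\"ahler by
Lemma~\ref{lem-kahler}, and Theorem~\ref{thm-known}\ref{item-J} applies.
\end{proof}

\subsection{The slope inequality}

Let $\Omega$ be an ample class on a projective manifold $M$ of dimension $n\geq2$, and let
$Z\subset M$ be a smooth divisor. Set
\[
\bar s=-n\,\frac{K_M\cdot\Omega^{n-1}}{\Omega^n},\qquad \Omega_x=(\Omega-xZ)|_Z .
\]
For $c>0$ we define
\begin{equation}\label{eq-F}
F_\Omega(Z,c)=c\,\Omega_0^{n-1}
-\int_0^c(c-x)\Big((n-1)K_Z\cdot\Omega_x^{n-2}+\bar s\,\Omega_x^{n-1}\Big)\,dx ,
\end{equation}
where the intersection numbers are computed on $Z$.

\begin{lemma}\cite{RT06}\label{lem-slope}
Assume that $\Omega$ is rational and $\Omega-cZ$ is nef. If $(M,\Omega)$ is K-semistable,
then $F_\Omega(Z,c)\geq0$.
\end{lemma}

\begin{proof}
We only have to translate the statement. Let
\[
a_0(x)=\frac{(\Omega-xZ)^n}{n!},\qquad
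a_1(x)=-\frac{K_M\cdot(\Omega-xZ)^{n-1}}{2(n-1)!},
\]
so that $\bar s=2a_1(0)/a_0(0)$. The number $c$ is at most the Seshadri constant of $Z$, so
by \cite[Thm.~4.2]{RT06} K-semistability implies
\[
\int_0^c\Big(a_1(x)+\frac{a_0'(x)}2\Big)dx\ \leq\ \frac{\bar s}{2}\int_0^ca_0(x)\,dx .
\]
In other words $\int_0^ch\geq0$, where $h=(n-1)!\,(\bar sa_0-2a_1-a_0')$. We have
$h(0)=\Omega_0^{n-1}$, and the adjunction formula gives
\[
h'(x)=-(n-1)K_Z\cdot\Omega_x^{n-2}-\bar s\,\Omega_x^{n-1}.
\]
Hence $\int_0^ch=c\,h(0)+\int_0^c(c-x)h'(x)\,dx=F_\Omega(Z,c)$.
\end{proof}

\section{Proof of the main theorem}

We first describe the surface and the bundle.

\begin{construction}\label{constr-surface}
Let $Y$ be the blow-up of $\PP^3$ at $(0:0:0:1)$, and let $S\subset Y$ be the strict
transform of the sextic
\[
f_4\,x_3^2+f_5\,x_3+f_6=0,
\]
where the $f_d\in\C[x_0,x_1,x_2]$ are very general forms of degree $d$. Thus $S$ is a very
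general member of the very ample linear system $|\sO_Y(2,4)|$ on
$Y\subset\PP^3\times\PP^2$. It is smooth and, by the Lefschetz theorem, simply connected.

Let $H$ be the pull-back to $S$ of the hyperplane class of $\PP^3$. Let $C$ be the
intersection of $S$ with the exceptional plane; it is the smooth quartic $f_4=0$, so it has
genus three. We have
\[
H^2=6,\qquad H\cdot C=0,\qquad C^2=-4 ,
\]
and $C$ is the only irreducible curve on which $H$ has degree zero. The forms $f_d$ have no
common zero in $\PP^2$, so the projection $S\to\PP^2$ is a finite double cover. It is
branched along the curve $f_5^2-4f_4f_6=0$ of degree ten. The pull-back $G=H-C$ of a line
is therefore ample, and
\[
K_S=2G,\qquad K_S^2=8,\qquad h^{2,0}(S)=6,\qquad \chi(\sO_S)=7 .
\]
Noether's formula gives $h^{1,1}(S)=62$. Since $h^{2,0}(S)>h^{2,0}(Y)$, the
Noether--Lefschetz theorem \cite[Sect.~3.3.2]{Voi03} shows that
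\begin{equation}\label{eq-NS}
\NS(S)_\R=\R H\oplus\R C .
\end{equation}
In particular $\NS(S)^\perp\neq0$. Writing $uH-wC=(u-w)H+wG$, we see that
\begin{equation}\label{eq-ample}
uH-wC\ \text{ is ample if }\ u\geq w>0 .
\end{equation}
Finally the pull-back of the plane quartic $f_4=0$ contains $C$, so $4G-C=4H-5C$ is the
class of a nonzero effective divisor.
\end{construction}

\begin{construction}\label{constr-bundle}
Set $L=100\,C-H$. Then
\[
L^2=-39994,\qquad K_S\cdot L=788,\qquad L\cdot(uH-wC)=400w-6u .
\]
By Riemann--Roch on $S$ and on $C$ we have
\[
h^1(S,\sO_S(L))\geq-\chi(\sO_S(L))=20384,\qquad h^1(C,\sO_C(L))=402 .
\]
Hence some nonzero class in $H^1(S,\sO_S(L))$ restricts to zero on $C$. It defines an
extension
\begin{equation}\label{eq-extension}
0\longrightarrow\sO_S(L)\longrightarrow E\longrightarrow\sO_S\longrightarrow0
\end{equation}
that does not split on $S$, but splits on $C$.
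\end{construction}

The three-dimensional case of Theorem~\ref{thm-main} is the following statement. The other
cases will follow by taking products.

\begin{theorem}\label{thm-threefold}
The threefold $X=\PP(E)$ is simply connected and has no nonzero holomorphic vector field.
It carries a cscK metric. No polarisation of $X$ is K-semistable, and no ample class
contains an extremal metric.
\end{theorem}

\begin{proof}
Let $\pi\colon X\to S$ be the projection. There are four steps.

\medskip
{\em Step 1. We construct the metric.}
Consider the ample class $A=67H-C=66H+G$. We have $L\cdot A=-2$. Moreover $C\cdot A=4$, and
$D\cdot A\geq66$ for every other irreducible curve $D$. By Proposition~\ref{prop-lift} there
is a class $\omega$ with $\omega_\alg=A$ that contains a cscK metric. Since $\omega$ and $A$
have the same intersection numbers with divisors, $E$ is $\omega$-stable by
Lemma~\ref{lem-stable}. The surface $S$ is of general type, so $H^0(S,T_S)=0$, and
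Theorem~\ref{thm-known}\ref{item-Hong} gives a cscK metric on $X$.

A stable bundle is simple, so $H^0(X,T_{X/S})=H^0(S,\operatorname{End}_0E)=0$. Together with
$H^0(X,\pi^*T_S)=0$ this shows that $H^0(X,T_X)=0$. Clearly $X$ is simply connected.

\medskip
{\em Step 2. We describe the ample classes.}
Let $\Sigma=\PP(\sO_S(L))\subset X$. This section is the zero locus of the composition
$\sO_X(-1)\to\pi^*E\to\sO_X$, so $\sO_X(\Sigma)\simeq\sO_X(1)$ and
$\Sigma|_\Sigma=-L$. From now on we omit $\pi^*$ from the notation. The class
$\zeta=\Sigma+\frac12L$ satisfies
\begin{equation}\label{eq-zeta}
\zeta^2=\tfrac14L^2,\qquad K_X=-2\zeta+K_S .
\end{equation}
For a class $\gamma$ on $S$ we write $\gamma_\pm=\gamma\pm\frac12L$. Then
\begin{equation}\label{eq-pm}
\zeta+\gamma=\Sigma+\gamma_+,\qquad(\zeta+\gamma)|_\Sigma=\gamma_- .
\end{equation}
Let $\gamma\in\NS(S)_\R$. Using the second formula for the curves contained in $\Sigma$ and
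the first one for the other curves, we obtain:
\begin{equation}\label{eq-nef}
\text{if $\gamma_+$ and $\gamma_-$ are ample, then $\zeta+\gamma$ is nef.}
\end{equation}
The hypothesis is open in $\gamma$, so $\zeta+\gamma$ is then even ample.

Conversely let $\Omega$ be an ample class on $X$. By \eqref{eq-NS} we can rescale it so that
\[
\Omega=\zeta+\gamma,\qquad\gamma=uH-wC,\qquad
\gamma_\pm=\big(u\mp\tfrac12\big)H-(w\mp50)\,C .
\]
Since \eqref{eq-extension} splits on $C$, there is a section of $\pi$ over $C$ that is
disjoint from $\Sigma$. The degree of $\Omega$ on this curve is
$\gamma_+\cdot C=4(w-50)$. The class $\gamma_-=\Omega|_\Sigma$ is ample, so it is positive on
$4H-5C$. These two facts give
\begin{equation}\label{eq-uw}
w>50,\qquad 6\big(u+\tfrac12\big)>5(w+50).
\end{equation}
In particular $100u>w$, and therefore
\[
\gamma_+=\frac{w-50}{w+50}\,\gamma_-+\frac{100u-w}{w+50}\,H
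\]
is ample. So is $\gamma=\frac12(\gamma_++\gamma_-)$.

From \eqref{eq-zeta} we compute
\begin{equation}\label{eq-numbers}
\Omega^3=3\gamma^2+\tfrac14L^2,\qquad
-K_X\cdot\Omega^2=2\gamma^2+\tfrac12L^2-2K_S\cdot\gamma .
\end{equation}
It is convenient to replace $\bar s=-3K_X\cdot\Omega^2/\Omega^3$ by
\begin{equation}\label{eq-sigma}
\sigma:=2-\bar s=\frac{6K_S\cdot\gamma-L^2}{3\gamma^2+\frac14L^2}.
\end{equation}
Since $K_S\cdot\gamma>0$ and $L^2<0$, we have $\sigma>0$.

\medskip
{\em Step 3. If $u\leq66w$, then $\Omega-\Sigma$ is nef and $F_\Omega(\Sigma,1)<0$.}
The class $\Omega-\Sigma$ is the pull-back of $\gamma_+$, so it is nef. With $t=x-\frac12$ we
have $(\Omega-x\Sigma)|_\Sigma=\gamma+tL$. Thus \eqref{eq-F} reads
\[
F_\Omega(\Sigma,1)=\gamma_-^2-\int_{-1/2}^{1/2}\big(\tfrac12-t\big)\,\varphi(t)\,dt,
\qquad \varphi(t)=2K_S\cdot(\gamma+tL)+\bar s\,(\gamma+tL)^2 .
\]
By \eqref{eq-numbers} we have
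\begin{align*}
\int_{-1/2}^{1/2}\varphi(t)\,dt&=2K_S\cdot\gamma+\tfrac13\,\bar s\,\Omega^3
=2\gamma^2+\tfrac12L^2,\\
\int_{-1/2}^{1/2}t\,\varphi(t)\,dt&=\tfrac16\big(K_S\cdot L+\bar s\,\gamma\cdot L\big).
\end{align*}
Since $\gamma_-^2=\gamma^2-\gamma\cdot L+\frac14L^2$, we obtain
\[
6F_\Omega(\Sigma,1)=K_S\cdot L-(4+\sigma)\,\gamma\cdot L .
\]
If $u\leq66w$, then $\gamma\cdot L=400w-6u\geq4w>200$ by \eqref{eq-uw}. Hence the right-hand
side is smaller than $788-800<0$.

\medskip
{\em Step 4. If $u>66w$ and $Z=\pi^{-1}(C)$, then $\Omega-3wZ$ is nef and
$F_\Omega(Z,3w)<0$.}
The classes
\[
\gamma_\pm-3wC=\big(u\mp\tfrac12\big)H-(4w\mp50)\,C
\]
are ample by \eqref{eq-ample}, so $\Omega-3wZ$ is nef by \eqref{eq-nef}. On the ruled surface
$Z$ we have $\zeta^2=0$ and $K_Z=-2\zeta+K_C$, where $\deg K_C=4$. Moreover
$(\gamma-xC)\cdot C=4(w+x)$. Hence
\[
\Omega_x^2=8(w+x),\qquad K_Z\cdot\Omega_x=4-8(w+x),
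\]
and $2K_Z\cdot\Omega_x+\bar s\,\Omega_x^2=8-8\sigma(w+x)$. Substituting in \eqref{eq-F} we get
\[
F_\Omega(Z,c)=8cw-4c^2+8\sigma\Big(\frac{wc^2}{2}+\frac{c^3}{6}\Big),
\qquad\text{so}\qquad F_\Omega(Z,3w)=12w^2\,(6\sigma w-1).
\]
It remains to estimate $\sigma$. We have $u>66w>3300$, so \eqref{eq-sigma} gives
\[
\sigma=\frac{72u-48w+39994}{18u^2-12w^2-\frac{19997}{2}}
<\frac{85u}{17u^2}=\frac5u<\frac{5}{66w}.
\]
Thus $6\sigma w<1$, which finishes this step.

\medskip
By Steps 3 and 4 and Lemma~\ref{lem-slope}, no rational ample class on $X$ is K-semistable.
As $X$ has no nonzero holomorphic vector field, every extremal metric on $X$ is cscK. If an
ample class contained such a metric, so would the nearby rational classes by
Theorem~\ref{thm-known}\ref{item-open}. This contradicts
Theorem~\ref{thm-known}\ref{item-Don}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $X$ be as in Theorem~\ref{thm-threefold}, and assume that $m=n-3>0$. Let
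$B\subset\PP^{m+1}$ be a smooth hypersurface with ample canonical bundle. It has no nonzero
holomorphic vector field, it is simply connected if $m\geq2$, and it carries a
K\"ahler--Einstein metric by the theorem of Aubin and Yau. Hence $X\times B$ has no nonzero
holomorphic vector field and carries a cscK metric.

Since $X$ is simply connected, a rational ample class on $X\times B$ is a sum
$\Omega+\Omega_B$ of rational ample classes on the factors. The constant $\bar s$ is additive
for products. If $Z\subset X$ is a smooth divisor and we expand \eqref{eq-F} for $Z\times B$,
the term containing $K_B$ cancels with the contribution of $B$ to $\bar s$. What remains is
\[
F_{\Omega+\Omega_B}(Z\times B,c)=\binom{n-1}{2}\,\Omega_B^m\;F_\Omega(Z,c).
\]
So Steps 3 and 4 show that $\Omega+\Omega_B$ is not K-semistable, and we conclude as before.
\end{proof}

\section{Applications and complements}\label{section-applications}

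We start by checking that there is no example of dimension two. This is a consequence of
known existence results.

\begin{proposition}\label{prop-surfaces}
A projective surface $M$ that carries an extremal metric also carries an extremal Hodge
metric.
\end{proposition}

\begin{proof}
The extremal classes form an open subset of $H^{1,1}(M,\R)$ \cite{LS93}, so it is enough to
find one in $\NS(M)_\R$. There is nothing to prove if $h^{2,0}(M)=0$. Otherwise $M$ is
obtained by successive blow-ups of points from a surface $M_0$ with semiample canonical
bundle, and $M_0$ has a cscK metric in an ample class by \cite{JSS19}. None of these surfaces
is uniruled, so none of them has a nonzero holomorphic vector field with a zero
\cite{Lie78}. Under this assumption the theorem of Arezzo and Pacard \cite{AP06} says that if
$\kappa$ contains a cscK metric and $p$ is the blow-up of a point, with exceptional curve
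$e$, then $p^*\kappa-\epsilon e$ contains a cscK metric for small $\epsilon>0$. We conclude by
induction on the number of blow-ups.
\end{proof}

For Theorem~\ref{thm-family} we need to know that the surfaces of
Construction~\ref{constr-surface} acquire many rational $(1,1)$-classes under deformation.
Let $U$ be the Zariski open set of triples $t=(f_4,f_5,f_6)$ without common zero in $\PP^2$
for which the surface $S_t$ and the curve $C_t$ are smooth.

\begin{lemma}\label{lem-density}
Let $\Delta\subset U$ be a ball, and let $\mathcal H\to\Delta$ be the real vector bundle with
fibres $H^{1,1}(S_t,\R)$. Then the rational classes are dense in $\mathcal H$.
\end{lemma}

\begin{proof}
We apply Green's criterion \cite[Sect.~5.3.4]{Voi03}. Let $\lambda\in H^{1,1}(S_t,\R)$, and
consider the map
\[
\overline\nabla\lambda\colon T_tU\longrightarrow H^{0,2}(S_t)
\]
given by the infinitesimal variation of Hodge structure. If it is surjective, then the map
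$\mathcal H\to H^2(S_t,\R)$ defined by parallel transport is a submersion at $\lambda$, so
$\lambda$ is a limit of rational points of $\mathcal H$. Surjectivity is a Zariski open
condition on $\lambda\in H^{1,1}(S_t)$. Thus it is enough to find, for every $t$, one complex
class $\lambda$ that satisfies it.

The surface $S_t$ is the hypersurface $y^2=\Phi$ in $\PP(1,1,1,5)$, where
$\Phi=f_5^2-4f_4f_6$ defines a smooth plane curve. Let $P=\C[x_0,x_1,x_2]$, let $J\subset P$
be the Jacobian ideal of $\Phi$, and set $R=P/J$. By \cite{Ste77, Tu86} there are
identifications
\[
H^{1,1}_{\rm prim}(S_t)\simeq R_{12},\qquad H^{0,2}(S_t)\simeq R_{22},
\]
under which a first-order variation $\dot\Phi\in P_{10}$ acts by multiplication, up to a
nonzero constant. By Macaulay's theorem the pairings $R_i\times R_{24-i}\to R_{24}\simeq\C$
are perfect. The variations that come from $T_tU$ form the space $T=(f_4,f_5,f_6)_{10}$. The
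Koszul complex of the regular sequence $f_4,f_5,f_6$ shows that
\[
\dim T=28+21+15-3-1=60 .
\]

If $\lambda\in R_{12}$ satisfies $\lambda T\neq R_{22}$, there exists a nonzero $q\in R_2=P_2$
such that $\lambda$ is orthogonal to the image of $qT$ in $R_{12}$. This image has dimension
at least $60-\dim J_{12}\geq30$, since $J$ is generated by three forms of degree nine. So for
fixed $q$ these classes $\lambda$ form a subspace of codimension at least $30$. The point
$[q]$ varies in a projective space of dimension five, hence a general $\lambda$ satisfies
$\lambda T=R_{22}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-family}]
Over a dense Zariski open subset of $U$, the kernels of the restriction maps
$H^1(S_t,\sO(L))\to H^1(C_t,\sO(L))$ form a vector bundle of positive rank. Choose a very
general point of this subset and a small ball $\Delta$ centred at it. A nowhere vanishing
section over $\Delta$ defines a family of bundles $E_t$ as in
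Construction~\ref{constr-bundle}, and we set $X_t=\PP(E_t)$.

The equality \eqref{eq-NS} holds for $t$ outside a countable union of proper analytic
subsets. For these $t$, which include the centre, Theorem~\ref{thm-threefold} applies. This
gives the third statement. After shrinking $\Delta$, no $X_t$ has a nonzero holomorphic vector
field, and the first statement follows from Theorem~\ref{thm-known}\ref{item-open}.

By the same result the cscK classes form an open subset $\mathcal C$ of the bundle with fibres
\[
H^{1,1}(X_t,\R)=\R\zeta\oplus H^{1,1}(S_t,\R).
\]
The rational classes are dense in $\mathcal C$ by Lemma~\ref{lem-density}, and $\mathcal C$ maps
onto $\Delta$. This gives the second statement.
\end{proof}

We now turn to vector bundles. On a projective surface a K\"ahler class $\kappa$ defines the
same slopes as $\kappa_\alg$, which is ample \cite[Thm.~1.2.13]{Bou02}. So transcendental
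classes yield no new stable bundles. This fails in higher dimension:

\begin{theorem}\label{thm-bundle}
For every $n\geq3$, the manifold constructed in the proof of Theorem~\ref{thm-main} carries a
vector bundle $V$ of rank two that is stable for some K\"ahler class, but is not semistable
for any ample class.
\end{theorem}

By the Kobayashi--Hitchin correspondence \cite{UY86}, the bundle $V$ has a Hermite--Einstein
metric for some K\"ahler metric on the base, but not for any Hodge metric.

\begin{proof}
We begin with the threefold $X$ and keep the notation of the proof of
Theorem~\ref{thm-threefold}. Let $N=\sO_X(\Sigma-G)$. We have $\pi_*N=E^*(-G)$ and
$R^1\pi_*N=0$, and by Riemann--Roch
\[
\chi(S,E^*(-G))=\chi(\sO_S(-G))+\chi(\sO_S(-L-G))=10-19199<0 .
\]
Hence $H^1(X,N)\neq0$, and there is a nonsplit extension
\[
0\longrightarrow N\longrightarrow V\longrightarrow\sO_X\longrightarrow0 .
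\]
For every $\gamma\in H^{1,1}(S,\R)$ the formulas \eqref{eq-zeta} and \eqref{eq-pm} give
\begin{equation}\label{eq-degree}
N\cdot(\zeta+\gamma)^2=\gamma_-^2-2G\cdot\gamma .
\end{equation}

Assume that $\zeta+\gamma$ is ample, and write $\gamma_-=aH-bC$, so that $a=u+\frac12$ and
$b=w+50$. By \eqref{eq-uw} we have $100<b<\frac65a$. Therefore
\[
\gamma_-^2=6a^2-4b^2>\tfrac{6}{25}a^2>12a>12u-8w=2G\cdot\gamma .
\]
Thus $N$ has positive degree for every ample class, so it destabilises $V$.

Now fix $\gamma=4000H-60C$. The classes $\gamma_\pm$ are ample by \eqref{eq-ample}, so
$\zeta+\gamma$ is ample. Since $\gamma\cdot L=0$ we have $\gamma_+^2=\gamma_-^2$. Choose
$\tau\in\NS(S)^\perp$ such that $\tau^2=-\gamma_\pm^2$, and set
\[
\kappa_s=\zeta+\gamma+s\tau,\qquad\omega_\pm=\gamma_\pm+s\tau\qquad(0\leq s<1).
\]
The classes $\omega_\pm$ are K\"ahler by Lemma~\ref{lem-kahler}. Let us check with
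Theorem~\ref{thm-DP} that $\kappa_s$ is K\"ahler. On curves it has the same degree as
$\zeta+\gamma$. By \eqref{eq-pm} we have
\[
\kappa_s^2=\Sigma\cdot(\omega_++\omega_-)+\omega_+^2,\qquad
\kappa_s^3=\omega_+^2+\omega_+\cdot\omega_-+\omega_-^2>0 ,
\]
and $\kappa_s^2\cdot\Sigma=\omega_-^2>0$. If $W\neq\Sigma$ is an irreducible surface, both
terms in the formula for $\kappa_s^2$ are nonnegative on $W$. The second one is positive if
$W$ dominates $S$. Otherwise $W$ is the preimage of a curve, so it meets $\Sigma$ in a curve
and the first term is positive. Hence $\kappa_s$ is K\"ahler.

By \eqref{eq-degree} we have $N\cdot\kappa_s^2=(1-s^2)\gamma_-^2-2G\cdot\gamma$. This function
is strictly decreasing and vanishes at some $s_0\in(0,1)$. Fix an ample divisor $Q$ on $X$ and
$\eta>0$ such that $\kappa_s-\eta Q$ is K\"ahler for all $s$ near $s_0$. For these $s$, every
nonzero effective divisor $D$ satisfies $D\cdot\kappa_s^2\geq\eta^2D\cdot Q^2\geq\eta^2$. So if
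$s$ is slightly larger than $s_0$, the bundle $V$ is $\kappa_s$-stable by
Lemma~\ref{lem-stable}.

If $n>3$ we pull the extension back to $X\times B$, where it remains nonsplit. For K\"ahler
classes $\kappa$ on $X$ and $\kappa_B$ on $B$, the degree of $N$ with respect to
$\kappa+\kappa_B$ is $\binom{n-1}{2}\,\kappa_B^{n-3}\;N\cdot\kappa^2$. Thus the same argument
applies with the classes $\kappa_s+K_B$.
\end{proof}

\begin{remark}
The slope with respect to a K\"ahler class $\kappa$ depends only on the numerical curve class
defined by $\kappa^{n-1}$. In \cite{GT17, GRT16} the variation of moduli spaces of sheaves is
studied by means of the cone of $(n-1)$-st powers of ample classes. The line bundle $N$ is
positive on this cone and negative on $\kappa^{n-1}$ for a suitable K\"ahler class $\kappa$. So
the curve class of $\kappa^{n-1}$ need not even belong to the closed convex hull of the cone.
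\end{remark}

\end{document}
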